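\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cW{\mathcal W}\def\cA{\mathcal A}
\def\T{\mathbb T}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}
\def\eps{\varepsilon}\def\vt{\vartheta}\def\fm{\mathfrak m}\def\fM{\mathfrak M}

\title{The order of magnitude of the least value of $\sum_{n\le x}\frac{f(n)}{n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\delta(x)$ be the least value of $\sum_{n\le x}f(n)/n$ over completely multiplicative functions with $-1\le f(n)\le1$. We determine $\delta(x)$ up to a bounded factor, showing that
$$\delta(x)\asymp-\frac{\Psi(\log\log x)}{\log x},$$
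where $\Psi$ is the value of an explicit extremal problem for trigonometric polynomials and satisfies $\log\Psi(\ell)=\kappa\ell^{2/3}+O(\ell^{1/3})$ with $\kappa>0$. We do the same for truncations of $L(1,\chi)$, where the extremal problem has three real parameters and involves only $\zeta(s)$. This improves bounds of Granville and Soundararajan, Kerr and Klurman, and Klurman and Mangerel.
\end{abstract}

\maketitle

\section{Introduction}

For a quadratic character $\chi$, the series $\sum\chi(n)/n$ has the positive sum $L(1,\chi)$, but its truncations can be negative. Indeed, $\chi$ may agree with the Liouville function $\lambda$ on any initial segment of the integers, and Haselgrove~\cite{Has} disproved Tur\'an's suggestion~\cite{Tur} that $\sum_{n\le x}\lambda(n)/n$ is always positive.

Let $\cF$, $\cF_0$ and $\cF_1$ be the sets of completely multiplicative functions with values in $[-1,1]$, $\{-1,0,1\}$ and $\{-1,1\}$. Let $\delta(x)\le\delta_0(x)\le\delta_1(x)$ be the corresponding minima of $\sum_{n\le x}f(n)/n$, so that $\delta_0(x)$ is also the minimum over quadratic characters. Granville and Soundararajan~\cite{GS} proved for large $x$ that
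$$-(\log\log x)^{-3/5}\le\delta(x)\le\delta_1(x)\le-c/\log x,$$
and asked for the true size of these quantities. Kerr and Klurman~\cite{KK} replaced $3/5$ by $1-\eps$. The best bound in the literature is due to Klurman and Mangerel~\cite{KM}, who obtained
$$\delta(x)\ge-c(\log x)^{-1+2/\pi}.$$
For those $f\in\cF_1$ which equal $1$ at sufficiently many large primes they reached the exponent $-1+o(1)$. The scale $(\log\log x)^{2/3}$ already appears in that result and in their examples.

We find the order of magnitude of all three minima. Let $\cF[z]$ consist of the $f\in\cF$ with $f(p)=-1$ for all $p>z$. The Dirichlet series $F$ of such an $f$ is $\zeta(2s)/\zeta(s)$ times a finite Euler product. Put
$$K_f(\xi)=\frac{F(1+2\pi i\xi)}{2\pi i\xi},\qquad K_f(0)=F'(1)>0.$$
With $e(\theta)=e^{2\pi i\theta}$ and $G_-=\max(-G,0)$, define
\begin{equation}\label{eq:Psi}
\Psi_f(\ell)=\sup_{t,I}\int_0^1\Bigg(\sum_{|k|\le\log\ell}K_f(kt)\exp\Big(2\ell\int_Ie(-k\phi)\,d\phi\Big)e(k\theta)\Bigg)_{\!-}d\theta,
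\end{equation}
where $t>0$ and $I$ runs over the arcs of $\T=\R/\Z$ containing $0$. Let $\Psi(\ell)$ be the supremum of $\Psi_f(\ell)$ over $f\in\cF[\exp(\ell^3)]$.

\begin{theorem}\label{thm:main}
For all sufficiently large $x$,
$$\delta(x)\asymp-\frac{\Psi(\log\log x)}{\log x},\qquad \delta_0(x)\asymp\delta_1(x)\asymp-\frac{\Psi_\lambda(\log\log x)}{\log x}.$$
\end{theorem}

The size of $\Psi$ is governed by the theta series
$$\vt_{f,t,V}(\theta)=\sum_{k\in\Z}\frac{K_f(kt)}{K_f(0)}e^{-2\pi^2k^2V}e(k\theta).$$
Let $V_f$ be the supremum of the $V$ for which some $\vt_{f,t,V}$ takes a negative value, and let $V_*$ be the supremum of $V_f$ over $\bigcup_z\cF[z]$. Put $\kappa=(48V_*)^{1/3}$ and $\kappa_\lambda=(48V_\lambda)^{1/3}$. Both are positive and finite.

\begin{theorem}\label{thm:size}
We have $\log\Psi(\ell)=\kappa\ell^{2/3}+O(\ell^{1/3})$, and hence
$$\delta(x)=-\frac{\exp\big(\kappa(\log\log x)^{2/3}+O((\log\log x)^{1/3})\big)}{\log x}.$$
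The same holds for $\Psi_\lambda$, $\delta_0$ and $\delta_1$ with $\kappa_\lambda$ in place of $\kappa$.
\end{theorem}

These two theorems are unconditional. The functions $\vt_{f,t,V_*}$ are nonnegative. If they approach zero only in the generic way, then the order of magnitude has a closed form.

\begin{theorem}\label{thm:generic}
Suppose that $\vt+|\vt''|\gg1$ uniformly for all $\vt=\vt_{f,t,V_*}$. Then
$$\delta(x)\asymp-\frac{\exp\big(\kappa(\log\log x)^{2/3}\big)}{\log x\,\log\log x}.$$
If the hypothesis holds for the functions $\vt_{\lambda,t,V_\lambda}$, then the same estimate holds for $\delta_0$ and $\delta_1$ with $\kappa_\lambda$.
\end{theorem}

We have not verified this hypothesis, nor computed $\kappa$ or $\kappa_\lambda$. We also do not obtain an asymptotic formula, or decide whether $\delta(x)\sim\delta_1(x)$ as predicted in~\cite{GS}.

\subsection{Ideas of the proofs}
As in the example of~\cite{GS}, the primes near $x$ can be used to pick out the negative values of $s_f(u)=\sum_{n\le e^u}f(n)/n$. The problem is therefore to maximise $\int(s_f)_-$. Now $s_f$ is essentially the convolution of $s_\lambda$ with a compound Poisson measure having jumps $\log p$ at rate $(1+f(p))/p$. Negativity survives if $t\log p$ is close to an integer for these primes; functions with $f(p)$ periodic in $\log p$ also furnish the examples in~\cite{KM}. Projecting such an example to the circle gives~\eqref{eq:Psi}.

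The difficulty is to show that nothing else is better by more than a constant factor. A priori, $s_f$ could be negative only at rare values of $u$, where the relevant integers have unusually few prime factors. We exclude this with a Harnack type inequality, Proposition~\ref{prop:harnack}. It plays the part of the sumset estimates of~\cite{GKM,MS} used in~\cite{KK,KM}. We then confine the primes to a narrow Bohr set at bounded cost. Finally, we show that nearly extremal polynomials are close to parabolas where they are negative (Lemma~\ref{lem:parabola}), even if the hypothesis of Theorem~\ref{thm:generic} fails. This reduces the last comparison to one between variances.

\section{Preliminaries}

Throughout, $x$ is large and
$$L=\log x,\qquad\ell=\log\log x,\qquad\eta=\ell^{-1/3},\qquad y=\exp(\ell^3).$$
The letters $c,C$ denote positive constants which may vary. We identify $\T$ with $[-1/2,1/2)$ and measures with their densities. We write $\|\cdot\|$ for the $L^1$ or total variation norm, $\langle v\rangle$ for the unit mass at $v$, and $\widehat\mu(\xi)=\int e(-\xi v)\,d\mu(v)$. On $\R$ or $\T$ put $e^\nu=\sum_{n\ge0}\nu^{*n}/n!$, and for $\nu\ge0$ put
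$$\Pi(\nu)=e^{-\|\nu\|}e^\nu,\qquad\psi_\nu(\xi)=\int(1-\cos2\pi\xi v)\,d\nu(v).$$
Then $\Pi(\nu)$ is a probability measure, $|\widehat{\Pi(\nu)}|=e^{-\psi_\nu}$, and $\sqrt{\psi_\nu}$ is subadditive. The letter $\pi$, when used for a measure, denotes a probability measure. We often use that $\|(G*\pi)_-\|\le\|G_-\|$.

The prime number theorem gives $s_\lambda(u)\ll e^{-c\sqrt u}$. For $f\in\cF[z]$, comparing Euler products gives
\begin{equation}\label{eq:euler}
s_f=s_\lambda*e^{\nu_f},\qquad\nu_f=\sum_{p}\sum_{j\ge1}\frac{f(p)^j-(-1)^j}{jp^j}\langle j\log p\rangle .
\end{equation}
Thus $\widehat{s_f}=K_f$ and $\|s_f\|\asymp K_f(0)\asymp\exp\big(\sum_p(1+f(p))/p\big)$, which is $O(\ell^6)$ if $z=y$. Moreover
\begin{equation}\label{eq:beta}
\frac{K_f(\xi)}{K_f(0)}=\beta_f(\xi)\exp\Big(\sum_p\frac{1+f(p)}p\big(e(-\xi\log p)-1\big)\Big),
\end{equation}
where $\beta_f(\xi)=1+O(|\xi|)$ and $\beta_f(\xi)\ll(1+|\xi|)^{-2/3}$, uniformly in $f$ and $z$.

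\begin{lemma}\label{lem:model}
{\rm(i)} Let $f\in\cF$, and let $f_0\in\cF[y]$ agree with $f$ at the primes $p\le y$. There is a measure $0\le\nu\le2\,dv/v$ on $[\ell^3,L]$ such that
$$L\,s_f(L)_-\ll1+\|(s_{f_0}*e^\nu)_-\|.$$
{\rm(ii)} Let $f_0\in\cF[y]$, let $t\asymp1$, let $I$ be an arc, and let $\nu=2\cdot1_I(tv)\,dv/v$ on $[\ell^3,L/\ell^2]$. There is $f\in\cF$, equal to $f_0$ at $p\le y$ and to $\pm1$ at $p>y$, such that
$$L\,s_f(L)\le-\|(s_{f_0}*e^\nu)_-\|+O(1).$$
\end{lemma}

\begin{proof}
(i) We may assume $f\in\cF[x]$. The classical identity $\log=1*\Lambda$ gives
$$Ls_f(L)=\int_0^Ls_f+\sum_{d\le x}\frac{\Lambda(d)f(d)}ds_f(L-\log d).$$
The variation of $s_f$ on unit intervals is bounded, and $\sum_{d\le e^v}\Lambda(d)/d=v+\text{const}+O(e^{-c\sqrt v})$. By partial summation the last sum has modulus at most $\int_0^L|s_f|+O(1+|s_f(L)|)$. Hence $Ls_f(L)_-\ll1+\|(s_f)_-\|$.

Cut $[\ell^3,L]$ into intervals of length $\asymp L^{-10}$. On each of them, the sum of $1/p$ over $\log p$ in the interval is $(1+O(L^{-10}))\int dv/v$. There let $\nu$ be $dv/v$ times the weighted mean of $1+f(p)$. The terms of~\eqref{eq:euler} with $p>y$, $j\ge2$ have mass $O(1/y)$. Since $e^{\|\nu\|}\le L^2$ and $\|s_\lambda(\cdot+h)-s_\lambda\|\ll|h|^{1/2}$, we get $\|s_f-s_{f_0}*e^\nu\|=o(1)$.

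(ii) Obtain $f_1$ from $f_0$ by putting $f_1(p)=1$ when $\ell^3<\log p\le L/\ell^2$ and $t\log p\in I$. As in (i), $\|s_{f_1}-s_{f_0}*e^\nu\|=o(1)$. Rankin's trick with the weight $e^{\ell^2v/L}$ in~\eqref{eq:euler} gives $s_{f_1}(L)\ll1/L$ and $\int_{L/3}^\infty|s_{f_1}|\ll1$. Now change $f_1(p)$ from $-1$ to $1$ whenever $x^{2/3}<p\le x$ and $s_{f_1}(L-\log p)<0$. This lowers the sum up to $x$ by
$$\sum_{x^{2/3}<p\le x}\frac2p\,s_{f_1}(L-\log p)_-=2\int_0^{L/3}\frac{s_{f_1}(u)_-}{L-u}\,du+O(1/L).\qedhere$$
\end{proof}

\section{An extremal problem on the circle}

In Sections 3 to 7, $\cG$ is either $\cF$ or $\cF_0$, and $\Psi=\Psi(\ell)$, $V_*$, $\kappa$ are defined using only $f\in\cG$. The case $\cG=\cF_0$ is reduced to $f=\lambda$ in Section~\ref{sec:main}.

By~\eqref{eq:beta}, $V_*<\infty$. By~\cite{Has}, $s_\lambda$ is negative on an interval. Hence so is its image under $u\mapsto tu\bmod1$ for small $t$, and therefore $V_\lambda>0$. Increasing $V$ convolves $\vt_{f,t,V}$ with a Gaussian. So $\vt_{f,t,V}\ge0$ for $V\ge V_*$, and $\vt_{f,t,V}\gg_c1$ for $V\ge V_*+c$.

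A \emph{configuration} is a triple $(f,t,\nu)$ with $f\in\cG\cap\cF[y]$, $t>0$, and $0\le\nu\le2\ell$ on $\T$. We attach to it
$$W(\theta)=\sum_{|k|\le\log\ell}\frac{K_f(kt)}{K_f(0)}\widehat{\Pi(\nu)}(k)e(k\theta),\qquad N=\|\nu\|+\log K_f(0),$$
and call $e^N\|W_-\|$ its \emph{value}. Thus $\Psi$ is the supremum of the values with $\nu=2\ell1_I$, $0\in I$.

A configuration is \emph{$C$-regular} if $\nu([-C\eta,C\eta])\ge\ell^{2/3}/C$. Put $C_0=\max(\kappa,2/\kappa)$. Fix $C_1\ge2C_0$ large enough for Proposition~\ref{prop:freq}, and let \emph{regular} mean $2C_1$-regular. Arcs containing $0$ of mass at least $\frac12\kappa\ell^{2/3}$ are $C_0$-regular.

\subsection{Basic tools}
A measure of mass $n$ and density at most $2\ell$ has second moment at least $n^3/(48\ell^2)$. So for regular configurations $\psi_\nu(k)\gg k^2$ when $|k|\le\log\ell$, and always $\psi_\nu(k)\gg\|\nu\|^3/\ell^2$ when $k\ne0$. It follows that a regular configuration with $\min W<1/2$ satisfies
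\begin{equation}\label{eq:mass}
\psi_\nu(k_0)\ll1\ \text{ for some }1\le k_0\ll1,\qquad\|\nu\|\ll\ell^{2/3}.
\end{equation}
Suppose a measure $\nu$ dominates a measure on $[-r,r]$ with second moment $V\asymp1$, where $\eta\ll r\le\ell^{-1/5}$. Then Taylor's theorem gives
\begin{equation}\label{eq:gauss}
W=\vt_{f,t,V}*\pi+O(r)\quad\text{for some }\pi.
\end{equation}
By~\eqref{eq:beta}, $\vt_{f,t,V}=1+O(t^{-2/3})$, and it is also within $O(t)$ of an average of wrapped Gaussians of variance $V$. In this situation, therefore,
\begin{equation}\label{eq:t}
\min W\gg1\quad\text{unless}\quad t\asymp1.
\end{equation}

Let $\cW$ be the set of real functions on $\T$ with mean in $[1/2,1]$ and $|\widehat G(k)|\le Ce^{-k^2/C}$. We take $C$ so large that $\cW$ contains the polynomials of all regular configurations and all $\vt_{f,t,V}$ with $V\ge V_*/2$. This is a compact family of nonzero entire functions, closed under convolution with probability measures. Hence there is $m_0\ge1$ such that, for real $\theta$, each $G\in\cW$ has at most $m_0$ zeros $z_j$ with $|z_j-\theta|\le3$, and
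\begin{equation}\label{eq:zeros}
|G(z)|\asymp\prod_j|z-z_j|\quad(|z-\theta|\le2),\qquad G_r^*(\theta):=\max_{|\phi|\le r}|G(\theta+\phi)|\asymp\prod_j(r+|\theta-z_j|)
\end{equation}
for $0<r\le1$. A \emph{well} of $G$ is a component of $\{G<0\}$; there are at most $m_0$. By Cauchy's inequality,
\begin{equation}\label{eq:well}
G_-(\theta)\ll(w/r)\,G_r^*(\theta)\quad\text{if $\theta$ lies in a well of length at most }w\le r.
\end{equation}
Put $\eps=\ell^{-2m_0-1}$. The symbol $\eps'$ denotes any nonnegative number which is $O(\eps)$.

Let $Q=m_0+1$ and $m=2Q^4$. Let $\fM_w$ be the set of $\theta\in\T$ such that $q\theta$ is within $w$ of an integer for some $1\le q\le Q$. Call $\pi$ \emph{$w$-spread} if every translate of $\fM_w$ has $\pi$-measure at most $0.99$. This holds if $\pi$ has density at most $1/(4Qw)$. It also holds if $\pi$ gives mass at least $0.01$ both to $\{0\}$ and to
$$A_w=\{3w\le|\theta|\le1/(2Q^2)\},$$
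for example if $\pi=\Pi(\nu')$ with $\nu'$ of mass $1$ on $A_w$.

\begin{lemma}\label{lem:kill}
If $G\in\cW$ and $\pi_1,\dots,\pi_m$ are $w$-spread, then $\|(G*\pi_1*\dots*\pi_m)_-\|$ is at most twice the integral of $G_-$ over the wells of length at least $cw$.
\end{lemma}

\begin{proof}
Suppose $h_1,\dots,h_m\notin\fM_w$. By Dirichlet's theorem $h_i=a_i/q_i+u_i$ with $q_i\le Q$ and $w<q_i|u_i|\le1/Q$. At least $Q^2$ indices share the same $a$, $q$ and sign of $u_i$, say positive. Adding them in groups of $q$ gives, modulo $1$, numbers $w<b_1\le\dots\le b_Q\le1/Q$. Put $y_j=b_1+\dots+b_j$. Since $y_j-y_{j-1}\ge y_j/Q$, the discs with centres $\theta+y_j$ and radii $y_j/(3Q)$ are disjoint. One of them contains no zero of $G$, and then~\eqref{eq:zeros} gives $|G(\theta+y_j)|\gg G_w^*(\theta)$.

Let $X_i,X_i'$ be independent with law $\pi_i$. Given all the $X_i$, with probability at least $100^{-m}$ no $X_i-X_i'$ lies in $\fM_w$. Replacing any fixed subset of the $X_i$ by the $X_i'$ preserves the law $\pi=\pi_1*\dots*\pi_m$ of the sum. So the first paragraph, applied at $\theta-\sum X_i$, gives $G_w^**\pi\ll|G|*\pi$. By~\eqref{eq:well}, the wells shorter than $cw$ contribute at most $\frac12|G|*\pi$ to $G_-*\pi$. Now use $G=|G|-2G_-$.
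\end{proof}

\begin{lemma}\label{lem:cumulant}
There is a constant $C_2$ with the following property. Let $r\le\ell^{-1/10}$, $C_2r^2\le c_2\le\ell$ and $|c_j|\le c_2r^{j-2}$ for $j\ge3$, with all $c_j$ real. Then some $\pi$ satisfies
$$\widehat\pi(k)=\exp\Big(\sum_{j\ge1}c_j\frac{(-2\pi ik)^j}{j!}+O(\eps)\Big)\qquad(|k|\le\log\ell).$$
In particular, if $(f,t,\nu)$ and $(f,t,\nu')$ are regular and $\nu-\nu'$ has moments $c_j$, then $W=W'*\pi+O(\eps)$.
\end{lemma}

\begin{proof}
The term $c_1$ is a translation. Let $n=\lfloor c_2/(C_2r^2)\rfloor$ and $s^2=c_2/n$, and fix a large integer $M$. Gauss--Hermite quadrature gives positive weights on $M+1$ points with the first $M$ moments of the standard Gaussian. For $j\ge3$ we have $|c_j|/(ns^j)\le C_2^{-1/2}$. So for large $C_2$ we can perturb the weights to obtain a probability measure with mean $0$ and cumulants $c_j/(ns^j)$ for $2\le j\le M$. Dilate it by $s$ and take the $n$-fold convolution. The error in the exponent is $O(n(s\log\ell)^{M+1})=O(\eps)$.
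\end{proof}

\begin{lemma}\label{lem:offset}
Take a $C_1$-regular configuration with $\min W*\pi\le\eps'$. Remove any part of $\nu$ of mass $1$, and let $W'$ be the new polynomial. Then
$$\ell^{-2m_0}+\|(W*\pi-\eps')_-\|\ll\|(W'*\pi)_-\|.$$
\end{lemma}

\begin{proof}
Let $\nu'$ be the part removed and $G=W'*\pi$, so that $W*\pi=G*\Pi(\nu')$. Since $\nu'\le2\ell$, \eqref{eq:zeros} gives $|G|*\Pi(\nu')\gg\ell^{-m_0}$ everywhere. Hence $\max G_-\gg\ell^{-m_0}$, and as $G'\ll1$ we get $\|G_-\|\gg\ell^{-2m_0}$. Finally $\|(W*\pi-\eps')_-\|\le\|G_-\|+\eps'$.
\end{proof}

\begin{prop}\label{prop:size}
We have $\log\Psi=\kappa\ell^{2/3}+O(\ell^{1/3})$.
\end{prop}

\begin{proof}
If $2\ell1_I$ has mass $n\asymp\ell^{2/3}$ and centre $z$, with $0\in I$, its moments satisfy
\begin{equation}\label{eq:arc}
\fm_2=\frac{n^3}{48\ell^2}+nz^2,\qquad\fm_3\ll|z|,\qquad|\fm_j|\le n(C\eta)^j.
\end{equation}
Let $B$ be a large constant. Suppose $n\ge\kappa\ell^{2/3}+B\ell^{1/3}$ and $\min W<0$. Then $n\ll\ell^{2/3}$ by~\eqref{eq:mass}. With $V=V_*+\eta$ we have $\fm_2-V\gg B\eta+nz^2\gg\sqrt{B/\eta}\,|z|$. So Lemma~\ref{lem:cumulant} applies with $r=\sqrt\eta$, $c_2=\fm_2-V$ and $c_j=\fm_j$ otherwise. It gives $W=\vt_{f,t,V}*\pi+O(\eps)$. But $\vt_{f,t,V}\gg\eta^{m_0/2}$, by~\eqref{eq:zeros} applied to $\vt_{f,t,V_*}\ge0$. This contradiction proves the upper bound.

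Now let $V=V_*-\eta$ and choose $f,t$ with $\min\vt_{f,t,V}<0$. By~\eqref{eq:euler}, the primes $p>y$ act as convolution with a probability measure, up to $O(1/y)$. So we may take $f\in\cF[y]$ with $\min\vt_{f,t,V}\le\eps$. For the centred arc with $\fm_2=V-B\eta$, Lemma~\ref{lem:cumulant} gives $\vt_{f,t,V}=W*\pi+O(\eps)$. Hence $\min W\le\eps'$. Shortening the arc and using Lemma~\ref{lem:offset}, we get $\Psi\gg e^N\ell^{-2m_0}$.
\end{proof}

\subsection{Perturbing a configuration}
Let $T$ be a large constant, to be fixed in Lemma~\ref{lem:thick}, and put $\gamma=\eta/(8C_1)$. Call $g:\T\to[0,2]$ \emph{thick} if $\|g\|\ge T\eta$. For $k\ge0$ let
$$M_k=\sup e^N\|(W*\sigma)_-\|,$$
over regular configurations and convolutions $\sigma$ of $k$ thick functions. The constants in the next two lemmas do not depend on $T$ or $k$.

\begin{lemma}\label{lem:scale}
If a $C_1$-regular configuration has $\nu\le2\ell'$ with $\ell'\le\ell$, then for all such $\sigma$,
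$$e^N\|((W-\eps')*\sigma)_-\|\ll e^{-2\gamma(\ell-\ell')}M_k.$$
\end{lemma}

\begin{proof}
Let $B=2\gamma(\ell-\ell')$. If $B\ll1$, use Lemma~\ref{lem:offset}. Otherwise remove mass $B$ from $\nu$ in $\gamma\le|\theta|\le C_1\eta$, which regularity allows, and add $2(\ell-\ell')1_{[-\gamma,\gamma]}$, of mass $2B$. This raises $N$ by $B$ and lowers the second moment by at least $B\gamma^2/3$. The $j$th moment changes by at most $3B(C_1\eta)^j$. Apply Lemma~\ref{lem:cumulant} with $r\asymp\eta$, and then Lemma~\ref{lem:offset}.
\end{proof}

\begin{lemma}\label{lem:wide}
Take a regular configuration with $\min W<1/2$, and let $1\le B\le1/\eta$. There is a measure $\nu'$ of mass $B$ on $|\theta|\ll\eta$ with $\nu+\nu'\le2\ell$. It satisfies $\int_EG*\Pi(\nu')\le\frac12\int_EG$ for every $G\in\cW$ and every well $E$ of $G$ with $|E|\ge CB\eta$.

Consequently, the wells of $W*\sigma$ of length at least $\tau\eta$ contribute $O(e^{-c\tau}M_k)$ to $e^N\|(W*\sigma)_-\|$.
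\end{lemma}

\begin{proof}
There is room for $\nu'$ by~\eqref{eq:mass}. By~\eqref{eq:zeros}, translating $G$ by $u|E|$ changes $\int_EG$ by $O(|u|(1+|u|)^{m_0}\int_E|G|)$. A sample of $\Pi(\nu')$ is at most $O(\eta)$ times a Poisson variable of mean $B$. This proves the first claim. The second follows since $(f,t,\nu+\nu')$ is regular and has $N$ larger by $B$.
\end{proof}

With Lemma~\ref{lem:kill}, this shows that for regular configurations and $\tau\eta$-spread $\pi_i$,
\begin{equation}\label{eq:killed}
e^N\|(W*\sigma*\pi_1*\dots*\pi_m)_-\|\ll e^{-c\tau}M_k.
\end{equation}

\begin{lemma}\label{lem:thick}
If $T$ is large enough, then $M_k\ll(\gamma/2)^kM_0$ uniformly in $k$.
\end{lemma}

\begin{proof}
Let $G=e^NW*g_1*\dots*g_{k-1}$. Pointwise, $(G*g_k)_-\le2M_{k-1}$. By Lemma~\ref{lem:wide}, the wells of $G*g_k$ longer than $C\eta$ contribute at most $M_k/2$. Hence $M_k\le C\eta M_{k-1}$.

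Let $E$ and $E'$ be the unions of the wells of $G*g_k$ and of $G$ which are shorter than $T\eta/(4m_0^2)$. Then $\int_{E-E'}g_k\le T\eta$. Choose $0\le g_k'\le g_k$ of mass exactly $T\eta$ and equal to $g_k$ on $E-E'$. Only the long wells of $G$ contribute to $G_-*(g_k-g_k')$ on $E$. So Lemma~\ref{lem:wide} gives
$$\|(G*g_k)_-\|\le\|(G*g_k')_-\|+O(Te^{-cT}\eta M_{k-1}).$$
If $k\ge m$, make this replacement for $m$ factors in turn. Each $g_i'/(T\eta)$ is $cT\eta$-spread, so~\eqref{eq:killed} yields $M_k\le CT^me^{-cT}\eta^mM_{k-m}$. Take $T$ large and iterate.
\end{proof}

\subsection{Nearly extremal configurations}
Call a configuration \emph{primitive} if it is $C_0$-regular and $\frac1r\sum_{a=1}^rW(\theta+a/r)\gg1$ for all $\theta$ and all integers $r\ge2$. If it is primitive and $\min W*\pi\le\eps'$, then $W*\pi$ is not uniformly close to any of its averages of this kind. Therefore
\begin{equation}\label{eq:gcd}
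\text{the integers }1\le j\le C\text{ with }|\widehat W(j)\widehat\pi(j)|\ge c\text{ have greatest common divisor }1.
\end{equation}
Write $\phi_p=t\log p\in\T$. By~\eqref{eq:beta} and subadditivity, \eqref{eq:gcd} implies
\begin{equation}\label{eq:second}
\int\theta^2\,d\nu+\sum_p\frac{1+f(p)}p\phi_p^2\ll1.
\end{equation}

\begin{lemma}\label{lem:primitive}
Let $(f,t,\nu)$ be regular with $\min W\le\eps'$ and $\|\nu\|\ge(\kappa-o(1))\ell^{2/3}$. There is an integer $1\le q\ll1$ such that, with $\nu'$ the image of $\nu$ under $\theta\mapsto q\theta$, the configuration $(f,qt,\nu')$ is primitive and $W(\theta)=W'(q\theta)+O(\eps)$. For arcs containing $0$ we have $q=1$.
\end{lemma}

\begin{proof}
By~\eqref{eq:mass}, all but $O(\ell^{1/2})$ of the mass lies within $\ell^{-1/4}$ of the points $a/k_0$. Let $q^{-1}\Z/\Z$ be generated by those points which have mass at least $\ell^{1/2}$ within this distance. If $q\nmid k$ and $|k|\le\log\ell$, then $\psi_\nu(k)\gg\ell^{1/2}$. This gives the formula for $W$.

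The image of the mass near $q^{-1}\Z/\Z$ lies in $|\theta|\le q\ell^{-1/4}$ and has total at least $(\kappa-o(1))\ell^{2/3}$. Its second moment $V$ therefore satisfies $V_*-o(1)\le V\ll\psi_\nu(k_0)\ll1$. By~\eqref{eq:gauss} and $\min W'\le\eps'$, we must have $V=V_*+o(1)$. Chebyshev's inequality now gives $C_0$-regularity. The average of $\vt_{f,qt,V}(\theta+a/r)$ is $\vt_{f,rqt,r^2V}(r\theta)\gg1$, so~\eqref{eq:gauss} gives primitivity.
\end{proof}

\begin{lemma}\label{lem:arcs}
We have $M_0\asymp\Psi$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:size}, $M_0\ge\Psi$. By Lemmas~\ref{lem:primitive} and~\ref{lem:offset}, some $C_1$-regular configuration of value $\gg M_0$ satisfies~\eqref{eq:second}. Let $w=\tau\eta$, with $\tau$ a large constant. Then $\nu(A_w)<m$, since otherwise we could split off $m$ pieces of mass $1$ and contradict~\eqref{eq:killed}. So the mass outside $[-3w,3w]$ is bounded, and after deleting it the value is still $\gg M_0$.

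Let $I\subset[-3w,3w]$ be the arc such that $2\ell1_I$ has the same mass and mean as $\nu$. The difference $\nu-2\ell1_I$ is nonpositive on $I$, nonnegative elsewhere, and annihilates linear functions. So it equals $H''$ for some $H\ge0$ supported in $[-3w,3w]$, and its moments are $j(j-1)\int\theta^{j-2}H$. By~\eqref{eq:gauss}, the second moments of $\nu$ and hence of $2\ell1_I$ are at most $V_*+o(1)$. Thus $I$ has centre $o(\eta)$. Shorten $I$ at one end by a large constant mass. Then Lemma~\ref{lem:cumulant} applies with $r\asymp\eta$ to $\nu$ and the shortened arc, and Lemma~\ref{lem:offset} gives $M_0\ll\Psi$.
\end{proof}

In particular, by Lemma~\ref{lem:offset},
\begin{equation}\label{eq:top}
N\le\log\Psi+O(\log\ell)\quad\text{for $C_1$-regular configurations with }\min W\le\eps'.
\end{equation}

\begin{lemma}\label{lem:parabola}
Take a primitive configuration with $N\ge\log\Psi-(\log\ell)^{12}$. Let $(\alpha,\beta)$ be a well of $G=W*\pi-\eps'$. Then $\beta-\alpha\le w_0:=\eta\ell^{0.001}$, and for some $A\gg\ell^{-m_0}$,
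$$G(\theta)=A\big((\theta-\alpha)(\theta-\beta)+o(\eta^2)\big)\qquad(|\theta-\alpha|\le\eta\ell^{0.01}).$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:wide}, a longer well would allow us to add mass $c\ell^{0.001}$ and keep a negative value, contrary to~\eqref{eq:top}. The same holds after removing a bounded mass from $\nu$. So, with $r=\eta\ell^{0.002}$, Lemma~\ref{lem:kill} shows that $\nu(r<|\theta|\le2r)<m$.

By~\eqref{eq:zeros}, it suffices to show that $G$ has at most two zeros, counted with multiplicity, within $\eta\ell^{0.05}$ of $\alpha$. Suppose this fails along a sequence $\ell\to\infty$. Passing to a subsequence, we can choose $s=\eta\ell^{c}$ with $0.06<c<0.1$ so that each $|z_j-\alpha|/s$ tends to $0$ or $\infty$, and
$$G(\alpha+sz)/G_s^*(\alpha)\to\pm z^n,\qquad n\ge3,$$
locally uniformly in $\mathbb C$.

Let $\fm_j$ be the moments of $\nu|_{[-r,r]}$. Then $\fm_2\asymp1$ by regularity and~\eqref{eq:second}. Say $\fm_1\le0$; the other case is the mirror image. Put $u=\min(s^3,s^2/|\fm_1|)$. Delete $\nu$ on $(r,2r]$, translate $\nu|_{[-r,r]}$ by $u$, and add mass $\ell^{0.01}$ in $|\theta|\ll\eta$, keeping the density at most $2\ell$. The moments change by
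$$\Delta_2=2u\fm_1+o(s^2),\qquad\Delta_3=3u\fm_2+o(s^3),\qquad\Delta_j=o(s^j)\ \text{ uniformly for }j\ge4.$$
Up to translation, $G$ becomes $\exp(\sum_{j\ge2}\Delta_j(-\partial)^j/j!)G$. Since $G$ has degree at most $\log\ell$ and $G_s^*\gg s^{m_0}$, we may truncate this operator at a bounded order. After rescaling and passing to a further subsequence, the new function tends to $\pm\exp(-a\partial^2-b\partial^3)z^n$, where $a,b\ge0$ are not both zero.

This polynomial takes a negative value. For the minus sign this is clear. If $b=0$ it is a rescaled Hermite polynomial. If $b>0$, then $q_n=\exp(-b\partial^3)z^n$ is a Gaussian average of it, and
$$q_{j+1}=zq_j-3bj(j-1)q_{j-2}.$$
By induction on $j\ge2$, this recurrence shows that $q_{j+1}$ is negative at the largest real zero of $q_j$.

Thus the new configuration has $\min W\le\eps'$, while $N$ has increased by $\ell^{0.01}-O(1)$. This contradicts~\eqref{eq:top}.
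\end{proof}

\section{Lower bounds for convolution exponentials}

The main result of this section is Proposition~\ref{prop:harnack}. We use Kneser's inequality~\cite{Kn}: nonempty compact subsets of a circle of measure $1$ satisfy $|A+B|\ge\min(1,|A|+|B|)$. The passage from one representation to many adapts Erd\H{o}s's argument on essential components~\cite{Er}.

\begin{lemma}\label{lem:sumset}
Let $0<\rho<1/10$, $n=\lceil C\rho^{-1}\log\rho^{-1}\rceil$ and $|h|\le1$. There is a random vector $(h_1,\dots,h_n)$ with sum $h$ such that
$$\P(h_i\in A_i\cup\{0\}\text{ for all }i)\ge\rho^{O(n)}$$
whenever each $A_i\subset[-1,1]$ has measure at least $\rho$ on each side of $0$.
\end{lemma}

\begin{proof}
First let $A'\subset[-1,1]$ be compact, with measure at least $\rho/4$ on each side. We claim that each $b\in[-4,4]$ is a sum of $O(1/\rho)$ elements of $A'$. Let $-p,p'$ be the extreme points of $A'$, where by symmetry $p\le p'$. By Kneser's inequality, sums of $l=\lceil4/\rho\rceil$ elements of $A'\cap[-p,0]$ cover $\R/p\Z$. Take the least $j$ with $jp'\ge lp+4$. Adding a suitable such sum to $jp'$ gives a number in $[4,lp+5]$ congruent to $b$. Subtracting $p$ at most $l+9/p$ times proves the claim.

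Next let $\Omega=[-2,2]$, let $S\subset\Omega$ with $\rho\le|S|<3$, and let $A$ be one of the $A_i$. Put $D(a)=|(S+a)\cap(\Omega\setminus S)|$. By averaging, there are $b$ and $X\subset S$ of diameter at most $1/2$ with $|X|\ge|S|/64$ and $X+b\subset\Omega\setminus S$. Write $b$ as in the claim, with $A'\subset A$. Order the summands so that a fixed point of $X$ always steps in the direction of $0$, until the steps of one sign run out. All intermediate translates of $X$ then lie in $\Omega$. So $|X|$ is at most the sum of $D(a)$ over the steps, and some $a\in A'$ has $D(a)\ge c\rho|S|$.

Since $A'$ was arbitrary, such $a$ form a set $A''\subset A$ with $|A''|\ge\rho/2$. We have $\int_{\Omega\setminus S}1_S*1_{A''}\ge c\rho|S||A''|$ and $1_S*1_{A''}\le|A''|$. Hence $1_S*1_A\gg\rho^3$ on a subset of $\Omega\setminus S$ of measure $\gg\rho|S|$.

Start from $S=A_1$ and adjoin these subsets repeatedly. After fewer than $n/2$ steps, the absolutely continuous part of the convolution of the measures $\langle0\rangle+1_{A_i}$ is at least $\rho^{O(n)}$ on a subset of $\Omega$ of measure $3$. Do the same with the remaining indices and convolve the two results at $h$. This gives a set $\mathcal J$ of at least two indices such that the convolution of the $1_{A_i}$, $i\in\mathcal J$, is at least $\rho^{O(n)}$ at $h$.

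To define the vector, choose $\mathcal J$ uniformly among sets of at least two indices and put $h_i=0$ outside it. Choose all but one of the other $h_i$ uniformly in $[-1,1]$, and let the sum determine the last.
\end{proof}

\begin{prop}\label{prop:harnack}
Let $\nu=a(v)\,dv/v$ on $[Y,U]$, with $0\le a\le d\le2$. Let $R\ge Y$, and let $\rho,n$ be as above. Then $e^\nu=b'+b''$ with $b',b''\ge0$, where
$$\|b''\|\le2(1+\|\nu\|)^n(10R/Y)^d(eU/Y)^{C\rho d},$$
and, for all Borel sets $E$ and $|h|\le R$,
$$b'(E-h)\le\big((2+\|\nu\|)/\rho\big)^{Cn}e^\nu(E).$$
\end{prop}

\begin{proof}
Let $\cA=\{v:a(v)\ge\rho d\}$. Call $v\in\cA$ good if $v\ge10R$ and $\cA$ has measure at least $\rho R$ in both $[v-R,v]$ and $[v,v+R]$. In any interval of length $R$, the points of $\cA$ failing one of the last two conditions have measure at most $2\rho R$. So the points which are not good have $\nu$-mass at most $d\log(10R/Y)+C\rho d\log(eU/Y)$.

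In $e^\nu=\sum\nu^{*l}/l!$, let $b'$ come from the tuples $(v_1,\dots,v_l)$ with $l\le10(1+\|\nu\|)$ and at least $n$ good entries. The bound for $\|b''\|$ follows. There are at most $l^n$ ways to specify $n$ good entries. Translate them by $R$ times the random vector of Lemma~\ref{lem:sumset} for $h/R$, whose law does not depend on the tuple. With probability $\rho^{O(n)}$ they all stay in $\cA$, and then the density of the tuple falls by a factor at most $(2/\rho)^n$. The sum increases by $h$, and the result follows by Fubini's theorem.
\end{proof}

We also need two Fourier estimates. The second follows an argument of Hal\'asz~\cite{Hal}.

\begin{lemma}\label{lem:L1}
Let $0\le\nu\le d\,dv/v$ on $[1,U]$, with $d\le2$. Let $\alpha,\omega$ be complex measures with $|\alpha|\le\nu$, and put $\mu=e^{-\|\nu\|}e^\alpha$. For $1\le Z\le U$,
$$\|\omega*\mu\|\ll\|\omega\|\Big(e^{-\nu(Z,U]}+\frac ZU\Big)+\Big(1+d\log\frac UZ\Big)\Big(\sup|\widehat\omega\widehat\mu|+\frac1Z\int|v|\,d|\omega|\Big).$$
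\end{lemma}

\begin{proof}
Restricting $\omega$ to $[-Z,Z]$ changes it by at most $Z^{-1}\int|v|\,d|\omega|$, so we assume it is supported there. Put $\chi=\omega*\mu$. The first term bounds $|\chi|$ outside $[Z,2U^2/Z]$, since $\Pi(\nu)$ has mean at most $2U$. We have $v\chi=(v\alpha)*\chi+(v\omega)*\mu$. On $[H,2H]$ with $H\ge Z$, only the part of $v\alpha$ on $[0,3H]$ matters, and it has density at most $d$. The Cauchy--Schwarz inequality and Plancherel's theorem give $|\chi|([H,2H])\ll d\sup|\widehat\chi|+H^{-1}\int|v|\,d|\omega|$. Sum over dyadic $H$.
\end{proof}

\begin{lemma}\label{lem:count}
Let $0\le\nu\le2\,dv/v$ on $[Y,L]$ have mass $M\gg\ell^{2/3}$, where $Y\ge1$, and let $1\le B\le M/2$. A $1/Y$-separated set on which $\psi_\nu\le B$ has $O(\sqrt B)$ elements.
\end{lemma}

\begin{proof}
Suppose $l$ separated points $\xi_i$ have $\psi_\nu\le M/2$. The mean value theorem for exponential sums gives $\int_Y^L|\sum e(\xi_iv)|^2\,dv/v\ll l\ell$. By Cauchy--Schwarz, $(lM)^2\ll Ml\ell$, so $l\ll\ell/M$. Now take $n$ separated points with $\psi_\nu\le B$, and put $r=\lfloor\sqrt{M/2B}\rfloor$. Their $r$-fold sums have $\psi_\nu\le M/2$ and include $r(n-1)+1$ separated points.
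\end{proof}

\section{Reduction to a single frequency}

Let $g:\T\times[Y,U]\to[0,2]$ be measurable, and write $\|g\|=\iint g\,d\theta\,dv/v$. Let $(\Theta,X)$ be the sum of the points of a Poisson process with intensity $g\,d\theta\,dv/v$, and let $\pi_w$ be the law of $\Theta$ given $X=w$. Define
$$J(G,g)=e^{\|g\|}\,\E\|(G*\pi_X)_-\|.$$

\begin{prop}\label{prop:freq}
Let $f\in\cG\cap\cF[y]$ and $0\le\nu\le2\,dv/v$ on $[\ell^3,L]$. Suppose that $\|(s_f*e^\nu)_-\|\ge\exp(\frac23\kappa\ell^{2/3})$. If $C_1$ is a large enough absolute constant, then
$$\|(s_f*e^\nu)_-\|\ll e^NJ(W-\eps,g)$$
for some $Y\le L$, some $C_1$-regular configuration $(f,t,\nu_0)$ with $\nu_0\le2\log Y$, and some $g:\T\times[Y,L]\to[0,2]$.
\end{prop}

\begin{proof}
We have $\|\nu\|\ge\frac12\kappa\ell^{2/3}$. Choose $\ell^3=Y_0<\dots<Y_{17}$ so that each $(Y_i,Y_{i+1}]$ has mass $M=\kappa\ell^{2/3}/34$. Then $Y_{i+1}/Y_i\ge e^{M/2}$. Let $\psi^+$ be the function $\psi$ of $\nu|_{(Y_{16},Y_{17}]}$. For some $a\in\{0,4,8,12\}$,
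\begin{equation}\label{eq:gap}
\psi^+(\xi)\le\ell^{0.45}\ \text{ and }\ |\xi|\le1/Y_a\quad\Longrightarrow\quad|\xi|<1/Y_{a+3}.
\end{equation}
Otherwise, the combinations of four counterexamples with integer coefficients in $[0,\ell^{0.1}]$ would give $\ell^{0.4}$ points, $1/Y_{16}$-separated, with $\psi^+\le16\ell^{0.65}$. This contradicts Lemma~\ref{lem:count}.

Let $S=\{\xi:\psi^+(\xi)\le\ell^{0.4}\}$. By~\eqref{eq:gap}, $S$ splits into clusters of diameter at most $1/Y_{a+3}$ which are $1/Y_a$ apart. Let $\Xi$ be a symmetric set of representatives containing $0$. It has $O(\ell^{0.2})$ elements. Put
$$\omega=K_f(0)^{-1}s_f*\Pi(\nu|_{[Y_0,Y_{a+1}]}),\qquad P(u)=\sum_{\xi\in\Xi}\widehat\omega(\xi)e(\xi u).$$
Then $\|\omega\|\ll1$, $\int|v|\,d|\omega|\ll Y_{a+1}$ and $\widehat\omega\ll e^{-\psi^-}$, where $\psi^-$ belongs to $\nu^-=\nu|_{(Y_a,Y_{a+1}]}$.

\emph{The frequency.} By Lemma~\ref{lem:count}, either $P\ge1/2$ everywhere, or some positive $\xi_1\in\Xi$ has $\psi^-(\xi_1)\ll1$. Assume the latter, and let $\xi\in\Xi$ have $\psi^-(\xi)\le B=(\log\ell)^{3/2}$. Let $r$ be a large constant integer. The points $j\xi+k\xi_1$ with $0\le j\le r$ and $0\le k\le r\sqrt B$ have $\psi^-\ll r^2B$. By Lemma~\ref{lem:count}, two of them are less than $1/Y_a$ apart, and these have different $j$. So by~\eqref{eq:gap}, $\xi$ is within $1/Y_{a+3}$ of $k't_1$, where $t_1=\xi_1/r!$ and $k'\ll\sqrt B$ is an integer.

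For half of the mass of $\nu^-$, the number $\xi_1v$ is within $O(\eta)$ of an integer. So for some reduced fraction $a'/q$ with $q\mid r!$, a part of $\nu^-$ of mass $\gg M$ has $t_1v\equiv a'/q+O(\eta)\pmod1$. This forces $q\mid k'$, as otherwise $\psi^-(\xi)\gg M$. Put $t=qt_1$.

Adjoin all $kt$ with $|k|\le\log\ell$ to $\Xi$, discard the old points within $1/Y_{a+3}$ of them, and redefine $P$ accordingly. By~\eqref{eq:gap} applied to $r!(\xi-kt)$, the new set is $c/Y_a$-separated. Its remaining old points have $\psi^->B$. Hence, with $\nu_0$ the image of $\nu|_{[Y_0,Y_{a+1}]}$ under $v\mapsto tv$,
$$P(u)=W(tu)+O(\ell e^{-B}).$$
Since $tY_a\gg1$, the image of $\nu^-$ has density $O(\ell)$, and it has mass $\gg\ell^{2/3}$ in $|\theta|\ll\eta$. By~\eqref{eq:t}, either $P\gg1$ or $t\asymp1$. In the latter case $(f,t,\nu_0)$ is $C_1$-regular and $\nu_0\le2\log Y$, where $Y=Y_{a+1}-1/t$.

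\emph{Replacing $\omega$ by $P$.} This step applies in all cases. Let $R=Y_{a+2}$ and $\varphi(u)=e^{-|u|/R}/(2R)$. Put
$$\Delta=\omega-P\varphi,\qquad\mu=\Pi(\nu|_{(Y_{a+1},Y_{17}]}),\qquad b=e^{\nu|_{(Y_{17},L]}}.$$
As $\widehat\varphi(\xi)=(1+(2\pi R\xi)^2)^{-1}$, we have $\widehat\Delta\ll\ell e^{-M/2}$ on $S$. Off $S$ we have $|\widehat\mu|\le\exp(-\ell^{0.4})$. Lemma~\ref{lem:L1} with $Z=Y_{16}$ gives $\|\Delta*\mu\|\ll\ell^2\exp(-\ell^{0.4})$.

Let $H=\ell^2Y_{17}$. By Rankin's trick, $|\Delta*\mu|$ and $\varphi*\mu$ have mass $O(L^{-3})$ outside $[-H,H]$. Apply Proposition~\ref{prop:harnack} to $b$, with $d=2$, $\rho=\ell^{-0.35}$ and shifts up to $2H$. It gives $\|b''\|\le\exp(O(\ell^{0.65}))$ and, since its constant is at most $\exp(\ell^{0.36})$,
$$(|\Delta*\mu|1_{[-H,H]})*b'\le\tfrac13\eps\,\varphi*\mu*b.$$
Therefore
\begin{equation}\label{eq:replace}
s_f*e^\nu\ge K_f(0)e^{(a+1)M}\big((P-\eps/3)\varphi\big)*e^{\nu|_{(Y_{a+1},L]}},
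\end{equation}
up to an error of norm at most $\exp(17M+O(\ell^{0.65}))$. By hypothesis this error is negligible, and the case $P\gg1$ cannot occur.

Finally cut $(Y_{a+1},L]$ into intervals of length $1/t$. Replace each jump $v$ by $(tv,v')\in\T\times[Y,L]$, where $v'$ is drawn independently from the preceding interval with density proportional to $1/v'$. The resulting intensity is $g\,d\theta\,dv'/v'$ with $g\le2$. Terms with more than $\ell^2$ jumps are negligible. In the others, $\varphi$ changes by a factor $1+O(\ell^2/R)$. So the right side of~\eqref{eq:replace} is at least
$$e^{N+\|g\|}\,\E\big[((W-\eps)*\pi_X)(tu)\,\varphi(u-X)\big],$$
up to a negligible error. Take negative parts and integrate over $u$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:size}}\label{sec:main}

The remaining ingredient is proved in the next section.

\begin{prop}\label{prop:cylinder}
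If $(f,t,\nu)$ is $C_1$-regular, $\nu\le2\log Y$ and $g:\T\times[Y,L]\to[0,2]$, then $e^NJ(W-\eps,g)\ll\Psi$.
\end{prop}

Lemma~\ref{lem:model}(i) and Propositions~\ref{prop:size}, \ref{prop:freq} and~\ref{prop:cylinder} give $s_f(L)\ge-C\Psi/L$ for every $f\in\cG$.

For the converse, take any configuration $(f,t,2\ell1_I)$ with $0\in I$ and value $\gg\Psi$. By~\eqref{eq:mass}, \eqref{eq:t} and~\eqref{eq:top}, we have $|I|\asymp\eta$, $t\asymp1$ and $\|W_-\|\ge\ell^{-O(1)}$. For such an arc $\psi(k)\gg\min(k^2,\ell^{2/3})$. So by~\eqref{eq:beta} and Parseval's identity, restoring the terms $|k|>\log\ell$ changes $W$ by $O(\exp(-c\log^2\ell))$ in norm.

Let $\nu$ be as in Lemma~\ref{lem:model}(ii). Its image under $v\mapsto tv$ is $2(\ell-5\log\ell+o(1))1_I$, which is $2\ell1_I$ minus a nonnegative measure of mass $o(1)$. Taking images does not increase the norm of the negative part. Hence $\|(s_f*e^\nu)_-\|\gg\Psi$, and Lemma~\ref{lem:model}(ii) gives a function with sum at most $-c\Psi/L$. Taking $\cG=\cF$ proves both theorems for $\delta(x)$.

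Now let $\cG=\cF_0$. If $f(p)\in\{0,1\}$, the factor $(1+p^{-s})/(1-f(p)p^{-s})$ has nonnegative coefficients. So the prime $p$ acts on $W$ and $\vt$ by convolution with a probability measure. For $p>10$ this measure has mass at least $1-2/p$ at $0$ and at least $1/(2p)$ at $\phi_p$. In particular $V_*=V_\lambda$ and $\Psi_f\ll K_f(0)\Psi_\lambda$.

We claim that $K_f(0)\ll1$ for the configuration above, that is, $\sum_{f(p)\ne-1}1/p\ll1$. By~\eqref{eq:second}, the primes with $|\phi_p|>1/(2Q^2)$ contribute $O(1)$. Since $t\asymp1$, the prime number theorem gives
\begin{equation}\label{eq:smallphase}
\sum_{p\le y,\ |\phi_p|\le1/\log\ell}\frac1p\ll1.
\end{equation}
If the other primes contributed more than a large constant, we could form $m$ disjoint groups of them with $p>10$ and $0.1\le\sum1/p\le0.2$. Each group acts by a $(3\log\ell)^{-1}$-spread measure. Resetting these primes to $-1$ changes $N$ by $O(1)$, so~\eqref{eq:killed} and Lemma~\ref{lem:arcs} would make the value $o(\Psi)$. This proves the claim.

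Thus $\Psi\asymp\Psi_\lambda$ when $\cG=\cF_0$. We may therefore run the construction with $f=\lambda$, and it then produces a function in $\cF_1$. This proves both theorems for $\delta_0$ and $\delta_1$.\qed

\section{Proof of Proposition~\ref{prop:cylinder}}

Write $a(v)=\int g(\theta,v)\,d\theta$. Conditioning on the second coordinates of the points coming from $g'$, and using convexity, we obtain
\begin{equation}\label{eq:split}
J(G,g+g')\le\sum_{k\ge0}\frac1{k!}\int J\big(G*g'(\cdot,v_1)*\dots*g'(\cdot,v_k),g\big)\prod_i\frac{dv_i}{v_i}\le e^{\|g'\|}J(G,g).
\end{equation}
Also, $J$ is unchanged if we apply a \emph{shear} $(\theta,v)\mapsto(\theta+\xi v,v)$ to $g$, since this only translates each $\pi_w$.

\subsection*{Step 1: removing the thick scales}
Let $g'$ be the part of $g$ where $a(v)\ge T\eta$, and let $D$ be the $dv/v$-measure of this set. From now on $g$ denotes the remaining part, so $a\le T\eta$. Let $\sigma$ be a convolution of $k$ thick functions, $G=e^N(W-\eps)*\sigma$ and $J_0=J(G,g)$. We shall prove
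\begin{equation}\label{eq:goal}
J_0\ll2^ke^{-\gamma D}M_k+\|\sigma\|\big(L^{-3}+\Psi e^{-\log^{11}\ell}\,1_{k\le\log^8\ell}\big).
\end{equation}
This suffices. By Lemmas~\ref{lem:thick} and~\ref{lem:arcs}, the first term contributes $\ll\Psi e^{-\gamma D}\sum(\gamma D)^k/k!=\Psi$ to~\eqref{eq:split}. The second contributes $o(\Psi)$, since $\|g'\|\le2\ell$.

We may assume that $J_0$ exceeds the second term in~\eqref{eq:goal}. We shall modify the data a bounded number of times, keeping the following properties. The configuration is $C_1$-regular with $\nu\le2\ell_0$, we have $G=e^N(W-\eps')*\sigma$, the function $g$ lives on $\T\times[Y,U]$ with $a\le T\eta$, and
\begin{equation}\label{eq:invariant}
J_0\ll(L/U)^\gamma J(G,g),\qquad\ell_0\le\log Y,\qquad\ell_0+\int_{a>0}\frac{dv}v\le\ell-D.
\end{equation}
For any $0\le\nu'\le2\int_{a>0}dv/v$ on $\T$, Lemma~\ref{lem:scale} with $\ell'=\min(\log U,\ell-D)$ gives
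\begin{equation}\label{eq:finish}
(L/U)^\gamma\|(G*e^{\nu'})_-\|\ll e^{-\gamma D}M_k.
\end{equation}
Taking $\nu'=0$, we get
\begin{equation}\label{eq:trivial}
J_0\ll e^{\|g\|}e^{-\gamma D}M_k.
\end{equation}
So at every stage we may assume that $\eta\log(U/Y)$ exceeds any prescribed constant.

\subsection*{Step 2: negativity is not a rare event}
Truncate $g$ at a point $U'$ maximising $J(G,g1_{v\le U'})U'^{-\gamma}$, and rename this point $U$. Then~\eqref{eq:invariant} persists. With $J=J(G,g)$ and $Y\le U'\le U$, maximality and~\eqref{eq:split} give
\begin{equation}\label{eq:growth}
J(G,g1_{v\le U'})\le(U'/U)^\gamma J,\qquad\int_{U'}^Ua(v)\frac{dv}v\ge\gamma\log\frac U{U'}.
\end{equation}
We claim that
\begin{equation}\label{eq:common}
\P(X\in E)\gg1,\qquad\text{where }E=\{w:e^{\|g\|}\|(G*\pi_w)_-\|\ge J/2\}.
\end{equation}

Let $\chi$ be the measure $e^{\|g\|}\|(G*\pi_w)_-\|\,\P(X\in dw)$, so that $\chi(E)\ge J/2$. Let $K$ be a large constant, $U'=Ue^{-K/\gamma}$ and $R=\ell^2U'$. By convexity $\chi\le\chi'*b$, where $\chi'$ is the analogous measure for $g1_{v\le U'}$ and $b$ is the exponential of $a(v)\,dv/v$ on $(U',U]$. We have $\|\chi'\|\le e^{-K}J$. Since $J\gg\|\sigma\|L^{-4}$, Rankin's trick gives $\chi'((R,\infty))\|b\|=o(J)$. Hence $b(E-h)\ge e^K/3$ for some $h\in[0,R]$.

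Apply Proposition~\ref{prop:harnack} to $b$, with $d=T\eta$ and a small constant $\rho$ independent of $K$. Then $\|b''\|\ll K^{O(1)}e^{K/2}$, so $b'(E-h)\ge1$ for large $K$. Thus $b(E-h')\gg1$ for every $h'\in[0,R]$. Since $\|b\|\ll1$, and the points with $v\le U'$ have sum at most $R$ with probability $1-o(1)$, we obtain~\eqref{eq:common}.

We record three more consequences of~\eqref{eq:growth}. For $j\in\Z$ put
$$\mu_j=\widehat{\pi_w}(j)\,\P(X\in dw),\qquad\psi(j,\xi)=\iint\big(1-\cos2\pi(j\theta+\xi v)\big)g\,d\theta\,\frac{dv}v.$$
Then $\mu_j$ has the form required in Lemma~\ref{lem:L1}, and $|\widehat{\mu_j}(\xi)|=e^{-\psi(j,\xi)}$. If $Y\le U'\le U$ and $|\xi|\ge1/U'$, the $v\in[U',U]$ with $\xi v$ within $c$ of an integer have $dv/v$-measure $O(c\log(eU/U'))$. As $a\le T\eta$, we get
\begin{equation}\label{eq:slow}
\psi(0,\xi)\ge c\eta\log(U/U')-1\quad(|\xi|\ge1/U'),\qquad\psi(0,\xi)\ll\eta\log(2+U|\xi|)\quad(\xi\in\R).
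\end{equation}
Lemma~\ref{lem:L1} with $\omega=\langle0\rangle$ and $Z=Ue^{-K/\gamma}$, for a large constant $K$, gives
\begin{equation}\label{eq:resonance}
\|\mu_j\|\gg1\quad\Longrightarrow\quad\psi^*(j):=\inf_\xi\psi(j,\xi)\ll1.
\end{equation}
The same lemma with $\omega=\langle v\rangle-\langle0\rangle$ and $Z=\sqrt{vU}$, together with~\eqref{eq:slow}, gives
\begin{equation}\label{eq:TV}
\|\langle v\rangle*\mu_0-\mu_0\|\ll(v/U)^{c\eta}\qquad(Y\le v\le U).
\end{equation}

\subsection*{Step 3: shortening the range}
Let $U_1=U\exp(-\eta^{-1}\log^6\ell)$ and $Z=\sqrt{UU_1}$. If $U_1>Y$, we move the part $v\le U_1$ of $g$ into the configuration, as follows. Let $\psi',\mu_j',\pi_w'$ belong to $g1_{v>U_1}$.

Call $(j,\xi)$ resonant if $|j|\le\log\ell$ and $\psi'(j,\xi)\le\log^2\ell$. If there is a resonant pair $(j_1,\xi_1)$ with $j_1\ne0$, shear so that $\xi_1=0$. Every resonant pair then has $\psi'(0,j_1\xi)\le4\log^4\ell$. Whether or not there is such a pair, \eqref{eq:slow}, which holds for $\psi'$ when $U'\ge U_1$, shows that all resonant pairs have $|\xi|\le1/Z$.

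Let $\nu_1$ be the image on $\T$ of the part $v\le U_1$ of the intensity. Write $\mu_j=\mu_j''*\mu_j'$, so that $\widehat{\mu_j''}(0)=\widehat{\Pi(\nu_1)}(j)$. Lemma~\ref{lem:L1} with $\omega=\mu_j''-\widehat{\mu_j''}(0)\langle0\rangle$ and $\mu=\mu_j'$ gives
$$\|\mu_j-\widehat{\Pi(\nu_1)}(j)\mu_j'\|\ll\exp(-\tfrac12\log^2\ell)\qquad(|j|\le\log\ell).$$
Let $p,p'$ be the densities of $\mu_0,\mu_0'$ on $(0,\infty)$. By Markov's inequality, for $w$ outside a set of $\mu_0$-measure $o(1)$, all these differences have density at most $\eps^2p(w)$ in modulus. For such $w$,
$$p'(w)\,(W-\eps'-\eps)*\sigma*\Pi(\nu_1)*\pi_w'\le p(w)\,(W-\eps')*\sigma*\pi_w.$$
Replace $\nu,\eps',Y,g$ by $\nu+\nu_1,\eps'+\eps,U_1,g1_{v>U_1}$. By~\eqref{eq:common}, the new value of $J$ is $\gg$ the old one, so~\eqref{eq:invariant} persists.

We now have $\|g\|\ll\log^6\ell$, and~\eqref{eq:trivial} proves~\eqref{eq:goal} if $k>\log^8\ell$. Otherwise put $\Phi=e^N\|(W-\eps')_-\|$. Lemmas~\ref{lem:scale} and~\ref{lem:arcs} give $\Phi\ll(U/L)^{2\gamma}\Psi$, whence
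$$\Psi e^{-\log^{11}\ell}\le J_0/\|\sigma\|\ll e^{\|g\|}(L/U)^\gamma\Phi\ll e^{\|g\|}\sqrt{\Psi\Phi}.$$
So $\min W\le\eps'$ and $N\ge\log\Psi-3\log^{11}\ell$. With $q$ as in Lemma~\ref{lem:primitive}, take the images of $\nu$, $g$ and the factors of $\sigma$ under $\theta\mapsto q\theta$. This preserves masses and upper bounds for densities. After increasing $\eps'$ we may therefore assume that the configuration is primitive. From now on Lemma~\ref{lem:parabola} applies to $G_0=(W-\eps')*\sigma/\|\sigma\|$.

\subsection*{Step 4: confining the phases}
Suppose $g$ is supported in $|\theta|\le r$, where $r\ge\eta\ell^{0.002}$; initially $r=1/2$. Put
$$r_1=\min(1,r\log^7\ell),\qquad r_2=r_1(w_0/r_1)^{1/m_0}.$$
Repeat Step 2. We show that, after a shear, the mass of $g$ in $|\theta|>r_2$ is bounded.

The process has more than $\log^7\ell$ points with probability at most $\exp(-\log^7\ell)$. Remove from $E$ those $w$ for which the conditional probability of this exceeds $\exp(-\log^6\ell)$. Then~\eqref{eq:common} still holds.

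For $w\in E$ choose $\theta_w$ with $G_0*\pi_w(\theta_w)<0$, and let $S=(G_0)^*_{r_1}(\theta_w)\gg\ell^{-m_0}$. All wells of $G_0$ have length at most $w_0$, so~\eqref{eq:well} gives
$$|G_0|*\pi_w(\theta_w)\le2(G_0)_-*\pi_w(\theta_w)\ll(w_0/r_1)S.$$
By~\eqref{eq:zeros}, a point within $r_1$ of $\theta_w$ at which $G_0\ll(w_0/r_1)S$ lies within $O(r_2)$ of a zero. So $\pi_w$ gives mass $\gg1$ to an arc of length $r_2$. With $H=\lceil1/r_2\rceil$, the Fej\'er kernel gives $\sum_{|j|\le H}|\widehat{\pi_w}(j)|\gg H$. Averaging over $E$ and using~\eqref{eq:resonance}, we find $\psi^*(j)\ll1$ for $\gg H$ integers $|j|\le H$. In the same way, \eqref{eq:gcd} and the pigeonhole principle give $\psi^*\ll1$ on a set of bounded integers with greatest common divisor $1$. As $\sqrt{\psi^*}$ is subadditive, $\psi^*(1)\ll1$.

A symmetric set of $\gg H$ integers in $[-H,H]$ which contains $1$ represents every $|j|\le H$ with $O(1)$ summands. Indeed, its Cayley graph modulo its largest element is connected and has degree $\gg H$, so has bounded diameter. Thus there are $\xi_j$ with $\psi(j,\xi_j)\ll1$ for all $1\le j\le H$. Shear so that $\xi_1=0$. Then $\psi(0,\xi_{j+1}-\xi_j)\ll1$. By~\eqref{eq:slow}, $|\xi_j|\le He^{O(1/\eta)}/U$, and hence $\psi(0,\xi_j)\ll1$. So $\psi(j,0)\ll1$ for all $1\le j\le H$. Averaging over $j$ bounds the mass in $|\theta|>r_2$.

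Delete this mass, which by~\eqref{eq:split} costs a bounded factor. Since $r_2/w_0=(r_1/w_0)^{1-1/m_0}$, after a bounded number of repetitions $g$ is supported in $|\theta|\le\eta\ell^{0.002}$.

\subsection*{Step 5: comparing variances}
Repeat Step 2 once more, and trim $E$ as in Step 4. Put
$$V=\frac1{48}\int_Y^Ua(v)^3\,\frac{dv}v.$$
Let $(\theta_i,v_i)$ be the points of the process. By Mecke's formula for Poisson processes and~\eqref{eq:TV},
$$\E\Big[1_E(X)\sum_i\frac{a(v_i)^2}{48}\Big]=\int_Y^U\frac{a(v)^3}{48}\,\P(X+v\in E)\,\frac{dv}v=V\,\P(X\in E)+O(\eta^2).$$
This remains true if we discard the outcomes with more than $\log^7\ell$ points. Given the $v_i$, the $\theta_i$ are independent with densities at most $2/a(v_i)$, and so have variances at least $a(v_i)^2/48$. By~\eqref{eq:common}, there is therefore $w\in E$ such that $\pi_w$ is within $O(\exp(-\log^6\ell))$ of a probability measure $\pi$ on $|\theta|\le\eta\ell^{0.003}$ with variance at least $V-O(\eta^2)$.

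Put $G_1=G_0-\eps$, so that $G_0*\pi_w\ge G_1*\pi$. The function $G_1*\pi$ is negative only near the wells of $G_1$. Let these have half-lengths $h_i$ and constants $A_i$ as in Lemma~\ref{lem:parabola}. Convolving a monic quadratic with $\pi$ translates it and adds the variance. Hence, for some constant $C_3$,
\begin{equation}\label{eq:quadratic}
\|(G_0*\pi_w)_-\|\le\frac43\sum_iA_i\max(h_i^2-V+C_3\eta^2,0)^{3/2}.
\end{equation}

Now let $K$ be a large constant, put $U'=Ue^{-K/\gamma}$, and define
$$\nu'(\theta)=\int_Y^{U'}2\cdot1_{|\theta|<a(v)/4}\,\frac{dv}v.$$
This measure is symmetric and has mass $\|g\|-O(1)$. By~\eqref{eq:growth} and H\"older's inequality, its second moment is at most $V-K\gamma^2/48\le V-(C_3+1)\eta^2$. So by Lemma~\ref{lem:parabola}, $\|(G_1*\Pi(\nu'))_-\|$ is at least the right side of~\eqref{eq:quadratic}. Since $w\in E$,
$$J\le2e^{N+\|g\|}\|\sigma\|\,\|(G_0*\pi_w)_-\|\ll e^N\|\sigma\|\,\|(G_1*e^{\nu'})_-\|.$$
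Now~\eqref{eq:invariant} and~\eqref{eq:finish}, with $\eps'+\eps$ in place of $\eps'$, give~\eqref{eq:goal}.\qed

\section{Proof of Theorem~\ref{thm:generic}}

We must show $\Psi\asymp\ell^{-1}\exp(\kappa\ell^{2/3})$. Consider an arc of centre $z$ and mass $n=\kappa\ell^{2/3}-D$, where $D\ll\ell^{1/3}$. By~\eqref{eq:arc}, its second moment is $V_*-u$ with
$$u=(\kappa^2/16+o(1))\eta^2D-nz^2.$$
If $u=o(1)$, then with $\vt=\vt_{f,t,V_*}$ we have, up to translation,
\begin{equation}\label{eq:expand}
W=\vt-\tfrac12u\vt''+O(u^2+|z|+\eta^2).
\end{equation}
Since $\vt\ge0$, the hypothesis shows that a point where $\vt$ is small lies near one of boundedly many local minima $\theta_0$, around which $\vt''\asymp1$.

As in Proposition~\ref{prop:size}, there are $f\in\cF[y]$ and $t$ with $\min\vt\le\eps'$. Take $z=0$ and $D$ a large constant. Then $W\le-c\eta^2$ on an interval of length $\gg\eta$, which gives the lower bound.

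Conversely, take an arc configuration of value at least $\Psi/2$. Then $D\ll\ell^{1/3}$ by Proposition~\ref{prop:size} and its proof, and $u=o(1)$ by~\eqref{eq:gauss}. We have $C|z|\le nz^2/4+O(\eta^2)$. So wherever $W<0$, \eqref{eq:expand} gives
$$W/\vt''\ge c\min\vt+c(\theta-\theta_0)^2-(\kappa^2/32+o(1))\eta^2D-O(\eta^2).$$
Hence $D\ge-O(1)$, $\min\vt\ll\eta$, and $\|W_-\|\ll\eta^3(1+|D|)^{3/2}$. The value is therefore $\ll K_f(0)\ell^{-1}\exp(\kappa\ell^{2/3})$. With $f=\lambda$ and $V_\lambda$ throughout, this completes the proof for $\Psi_\lambda$.

For $\Psi$ it remains to bound $K_f(0)$. The Euler product gives
$$\frac{\partial\vt}{\partial f(p)}(\theta)=\sum_{j\ge1}\frac{f(p)^{j-1}}{p^j}\big(\vt(\theta-j\phi_p)-\vt(\theta)\big).$$
If $p\ge C$ and $|\phi_p|\le c$, this is $\gg\phi_p^2/p$ at any global minimum where $\vt\le c$. Raise these $f(p)$ from $-1$ to their actual values, one at a time. All the intermediate series are nonnegative and satisfy the hypothesis, so
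$$\sum_{p\ge C,\ |\phi_p|\le c}\frac{1+f(p)}p\phi_p^2\ll\min\vt\ll\eta.$$
Together with~\eqref{eq:second} and~\eqref{eq:smallphase}, this gives $\sum_p(1+f(p))/p\ll1$, as required.\qed

\end{document}
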